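\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\partial}
\newcommand{\bR}{\mathbb R}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ou}{\bar u}
\newcommand{\jx}{\langle x\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{\Large\bf Multidimensional viscous shocks with unprepared initial data}
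\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We justify the small viscosity limit for curved multidimensional shocks with unprepared initial data. Earlier theorems construct special viscous solutions converging to a given inviscid shock. Here the data are prescribed, and may differ from the viscous profile by $O(1)$ in the shock layer. For Laplacian viscosity and under the uniform Evans condition, we prove convergence on a time interval independent of the viscosity, provided the one-dimensional problems obtained by freezing the data along the initial front relax to the profile plus diffusion waves. The system may be nonconservative, the shock may be Lax or undercompressive, and neither the shock nor the diffusion waves need be small.

We verify the relaxation condition for all layers near the profile, and for all layers of small variation when the shock is weak and the system strictly hyperbolic. In the latter case the viscous solutions having the \emph{same} discontinuous data as the inviscid shock converge to it.
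\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the limit $\eps\to0$ in the Cauchy problem for the $N\times N$ system
\begin{equation}\label{sys}
\D_tu+\sum_{j=1}^dA_j(u)\D_ju=\eps\Delta u,\qquad d\ge2,\ N\ge2,
\end{equation}
when the limiting solution has a curved shock. Gu\`es, M\'etivier, Williams and Zumbrun proved that a shock whose profiles satisfy a uniform Evans condition is the limit of a family of exact viscous solutions. They treated conservative Lax shocks in \cite{GMWZ2,GMWZ3,GMWZ4}, and nonconservative and undercompressive shocks in \cite{GMWZ7}. As in the one-dimensional theorems of \cite{GX,R}, the initial data of this family are part of the construction: they agree to high order with a matched asymptotic expansion. These results do not say what happens to the viscous solution that starts from the data of the inviscid one. The restriction to prepared data is pointed out in the introduction of \cite{GMWZ7}.

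In one dimension the restriction was removed in work of Hoff and Liu \cite{HL}, Yu \cite{Y}, and Bianchini and Bressan \cite{BB}. The recent multidimensional results \cite{CCVW,W} for the Navier--Stokes equations concern weak planar shocks, with data whose nonplanar part tends rapidly to zero in energy. We know of no earlier result with unprepared data for curved shocks of systems.

The difficulty is that an unprepared layer emits diffusion waves \cite{L}, of amplitude $(\eps/t)^{1/2}$ and width $(\eps t)^{1/2}$, along curved characteristic surfaces issuing from the initial front. Their gradient is of size $1/t$. They are therefore nonlinear at every time scale between $\eps$ and $1$, and Gronwall's inequality loses a large power of $\eps$. No high order expansion is at hand to pay for this loss.

\subsection{Inviscid shocks}

The $A_j$ are smooth on an open set $\cU^*\subset\bR^N$. Put $A(u,\nu)=\sum\nu_jA_j(u)$ and $y=(x_1,\dots,x_{d-1})$. The following two assumptions hold throughout.

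\begin{ass}\label{A1}
For $u$ in open sets $\cU_\pm\subset\cU^*$ and $\nu\ne0$:

(H1) The eigenvalues of $A(u,\nu)$ are real, semisimple and of constant multiplicity.

(H2) The bilinear map $\mathsf Q(e,e')=(d_uA(u,\nu)e)e'$ is symmetric on each eigenspace.
\end{ass}

(H2) is automatic for conservative systems and for strictly hyperbolic systems. If $\Pi$ is the spectral projector of an eigenvalue $\lambda$, then $\Pi\mathsf Q(e,e')=(d_u\lambda\cdot e)e'$ on the range of $\Pi$. So (H2) implies that $d_u\lambda$ vanishes on this range when $\lambda$ is multiple.

\begin{ass}\label{A2}
(H3) We are given on $[-T_0,T_0]$ a $C^\infty$ inviscid $\mathcal C_\cB$-shock $(U_+,U_-,\psi)$ for the viscosity $\Delta$ \cite[Definition 1.11]{GMWZ7}, with nonconstant profiles, and with $U_\pm$ and $d\psi$ constant outside a compact set.

(H4) The standard uniform Evans condition \cite[Definition 1.15]{GMWZ7} holds at each point of the front.
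\end{ass}

Thus $U=U_\pm(t,y,x)\in\cU_\pm$ solves the hyperbolic system for $\pm x\ge0$, where $x=x_d-\psi(t,y)$. With $u_\pm=U_\pm|_{x=0}$, the point $q=(u_+,u_-,d\psi)$ is a noncharacteristic Lax or undercompressive planar shock. Its profile $W(z,q)$ satisfies
\[
bW''=\cA_d(W)W',\quad W(\pm\infty)=u_\pm,\qquad
\cA_d(u)=A(u,(-\nabla_y\psi,1))-\psi_t,\quad b=1+|\nabla_y\psi|^2.
\]
The positive eigenvalues of $\cA_d(u_+)$ and the negative eigenvalues of $\cA_d(u_-)$ are called \emph{outgoing}, and the others \emph{incoming}. The index $i$ is reserved for outgoing eigenvalues.

\subsection{Initial layers}

We consider data
\begin{equation}\label{data}
u^\eps(0,y,\psi(0,y)+x)=U(0,y,x)+V(y,x/\eps),\qquad
|(z\D_z)^k\D_y^\alpha V|\le C_{k,\alpha}\langle z\rangle^{-2}.
\end{equation}
The layer $V$ may jump at $z=0$, and $V=0$ gives the inviscid data. We take $V$, as well as the functions $z_0$ and $M$ below, independent of $y$ for large $|y|$. For each $y$ the \emph{frozen problem} is
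\begin{equation}\label{frozen}
\ou_t+\cA_d(\ou)\ou_z=b\ou_{zz},\qquad \ou|_{t=0}=\ou_0:=u_\pm+V\ \text{ for }\pm z>0,
\end{equation}
where $q$ is evaluated at $(0,y)$.

Let $\lambda_i^0(y)$ be an outgoing eigenvalue and $M_i$ a vector in its eigenspace. The \emph{diffusion wave} of mass $M_i$ is the self-similar solution $\theta^0_i=t^{-1/2}\Theta_i((z-\lambda_i^0t)/\sqrt t;y,M_i)$, valued in that eigenspace, of
\begin{equation}\label{burg}
\theta_t+\lambda_i^0\theta_z+\tfrac12\big((d_u\lambda_i\cdot\theta)\theta\big)_z=b\theta_{zz},\qquad \int\theta\,dz=M_i.
\end{equation}
This is a Burgers or a heat equation. By Hopf's formula \cite{H}, $\Theta_i$ is smooth in all its arguments and has Gaussian decay.

\begin{defn}\label{adm}
The layer $V$ is \emph{admissible} if $\ou$ exists for all time with values in a compact subset of $\cU^*$, and there are continuous $z_0(y)$ and $M(y)=(M_i(y))$ such that
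\begin{equation}\label{relax}
\limsup_{t\to\infty}\ \sup_y\Big\|\ou(t)-W(\cdot-z_0)-\sum_i\theta_i^0(t)\Big\|_{L^1(dz)}=0.
\end{equation}
\end{defn}

No rate and no smallness are required in this definition.

\begin{thm}\label{main}
Let $V$ be admissible. There are $T,\eps_0,C>0$ such that for $0<\eps\le\eps_0$ the solution $u^\eps$ of \eqref{sys}, \eqref{data} exists on $[0,T]\times\bR^d$. There is a continuous front $\psi^\eps$ with $|\psi^\eps-\psi|\le C\eps^{2/3}$ such that, for $\pm x>0$,
\begin{equation}\label{conv}
\big|u^\eps(t,y,\psi^\eps+x)-U_\pm(t,y,x)-\big(W(x/\eps,q)-u_\pm\big)\big|\le C\Big(\frac{\eps}{t+\eps}\Big)^{1/2}.
\end{equation}
In particular $u^\eps$ converges to the inviscid shock in $L^p_{loc}$ for $p<\infty$, and locally uniformly off the front for $t>0$.
\end{thm}

\begin{thm}\label{basin}
(a) There are $m'$ and $\delta'>0$, depending on the shock, such that $V$ is admissible if $\langle z\rangle^2|(z\D_z)^k\D_y^\alpha(\ou_0-W)|\le\delta'$ for $k+|\alpha|\le m'$.

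(b) Suppose the system is strictly hyperbolic near a compact set containing the states $u_-(0,y)$. There is $\delta_*>0$, depending only on the system, this set and a bound for $\nabla_y\psi$, such that $V$ is admissible if $W$ and $\ou_0$ have total variation in $z$ less than $\delta_*$ for all $y$.
\end{thm}

When $V=0$, the variation of $\ou_0$ does not exceed that of $W$. This gives:

\begin{cor}\label{same}
In the setting of Theorem \ref{basin}(b), suppose the initial profiles have total variation less than $\delta_*$. Then the solutions of \eqref{sys} with the same initial data as the inviscid shock converge to it on some interval $[0,T]$, and satisfy \eqref{conv}.
\end{cor}

\begin{rem}
1. Hypothesis (H4) is the one already needed for prepared data. For weak extreme shocks of symmetric conservation laws it was verified by Freist\"uhler and Szmolyan, under the structural conditions of \cite{FS}.

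2. The rate in \eqref{conv} is attained if $M\not\equiv0$. Indeed we prove \eqref{B} below with $\delta$ as small as we please, at the cost of decreasing $T$.

3. The time $T$ may be smaller than $T_0$, since the proof needs the outgoing characteristic surfaces to remain smooth. We do not treat real viscosities or interactions of shocks.
\end{rem}

\subsection{Overview of the proof}

The proof has three steps. The first (section \ref{s3}) bounds derivatives tangent to the front and to all the outgoing surfaces. The bound grows like a power of $t/\eps$, but the exponent \emph{does not depend on the number of derivatives}. By interpolation, a few tangential derivatives then cost an arbitrarily small power of $t/\eps$.

The second step (section \ref{s4}) uses this to treat tangential terms as errors. A one-dimensional $L^1$ functional, modified to be quadratic below the level $\sqrt\eps$, compares the solution with the diffusion waves. Burgers' equation is an $L^1$ contraction, so their size does not matter. This recovers the sharp pointwise bounds on which the first step rests.

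The third step (section \ref{s5}) derives from \eqref{relax} the bounds needed to start the argument. It also shows that approximate relaxation implies exact relaxation, which combines with the $L^1$ stability theorem of \cite{BB} to give Theorem \ref{basin}(b).

The viscous front and the basic linear estimate come from \cite{GMWZ3,GMWZ7}. Vector fields tangent to several surfaces through an edge are classical \cite{MR,Me}, and conormal estimates with small viscosity go back to \cite{G}. We also borrow the pairing of high and low norms from \cite{K}, the weighting of approaching waves from \cite{Gl}, and quadratic corrections to diffusion waves from \cite{L,SX}. For conservative systems, relaxation of small perturbations to diffusion waves is studied in \cite{L,HRZ}.

\section{The rescaled problem}\label{s2}

\subsection{Viscous front and linearization}

From now on $t$ and $x$ stand for $t/\eps$ and $(x_d-\psi)/\eps$, while $y$ is not rescaled. The functions $U$, $d\psi$, $q$ are evaluated at $(\eps t,y,\eps x)$, and $\eps t\le T\le1$. We allow $\eps=0$. Then $T/\eps=\infty$ and the equation is \eqref{frozen}. Set
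\[
\nabla'=\eps\D_y,\quad\nabla=(\nabla',\D_x),\quad D_j=\eps\D_{y_j}-\psi_{y_j}\D_x\ \ (j<d),\quad D_d=\D_x .
\]
Norms in $x$ at fixed $(t,y)$ are written $\|\cdot\|_1,\|\cdot\|_2,\|\cdot\|_\infty$. The cutoff $\chi$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let
\[
u^a=W(x,q)+(1-\chi(x))(U_\pm-u_\pm),\qquad \ell=W'(0,q).
\]
Note that $\ell\ne0$, since $W'$ is a nonzero solution of a linear ODE. Given a solution $u$ and an initial value for $\phi(t,y)$, define $\phi$ and $v$ by
\begin{equation}\label{front}
u(t,y,x+\phi)=u^a+v,\qquad p_0+\ell\cdot v|_{x=0}=0,\qquad p=(p_0,p'):=(\phi_t-\eps^2\Delta_y\phi,\nabla'\phi).
\end{equation}
This is a semilinear heat equation for $\phi$, solvable as long as $u$ is smooth and bounded. With $p_d=0$, the function $\tilde u=u^a+v$ satisfies
\[
\tilde u_t-(\psi_t+p_0)\tilde u_x+\sum A_j(\tilde u)(D_j-p_j\D_x)\tilde u-\sum(D_j^2-2p_jD_j\D_x+p_j^2\D_x^2)\tilde u=0 .
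\]
Separating the terms of order one, of higher order, and of order zero in $(v,p)$, we write this as
\begin{equation}\label{eq}
\cL v-\cL_1p=Q+r.
\end{equation}
Let $\cL_0v=-bv_{xx}+\cA_d(W)v_x+(d\cA_d(W)v)W'$ and $\cM v=\cL_0v+(\ell\cdot v(0))W'$. Then
\begin{equation}\label{inner}
\begin{split}
&\cL=\D_t+\cL_0+O(1)(\nabla',\nabla'\nabla)+O(\eps\jx)\D_x+O(\eps),\\
&\cL_1p=p_0u^a_x+p'\,O(\nabla u^a,\nabla^2u^a).
\end{split}
\end{equation}
Each of $\nabla u^a$, $\nabla^2u^a$, $r/\eps$ is the sum of a layer part, which is $O(e^{-c|x|})$, and a slow part, which is $O(\eps)$ and supported in $|x|\le C/\eps$. These bounds are stable under $t\D_t$, $\jx\D_x$ and $\D_y$. Finally
\begin{equation}\label{Q}
Q=-\sum(dA_j(u^a)v)D_jv+\big\{v^2\nabla v,\ \ pv_x,\ \ p'\nabla^2v,\ \ (v,p)^2(\nabla u^a,\nabla^2u^a)\big\}.
\end{equation}
The braces denote a sum of products of the listed types, with bounded coefficients depending smoothly on $(v,p)$.

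\subsection{Consequences of the Evans condition}

We use (H4) only through the following known facts.

\begin{prop}[\cite{GMWZ3,GMWZ7}]\label{known}
(i) There is $\gamma_0$ such that for small $\eps>0$ and $\gamma_0\eps\le\gamma\le1$, solutions of $\cL v-\cL_1p=f$, $p_0+\ell\cdot v|_{x=0}=0$ that vanish in the past satisfy
\begin{equation}\label{E}
\gamma^{1/2}\|v\|+\|\nabla v\|+\|v|_{x=0}\|+\|\nabla'\phi\|\le C\gamma^{-1/2}\|f\|.
\end{equation}
The norms are $L^2$ norms in all variables with weight $e^{-\gamma t}$, up to any time $t_*\le T_0/\eps$.

(ii) For fixed $q$, $\zeta=\gamma+i\omega$, $0<\gamma\le1$ and $\rho=\min(1,(\gamma+\omega^2)^{1/2})$,
\begin{equation}\label{planar}
\rho^2\|v\|_2+\rho\|v_x\|_2+\rho|v(0)|\le C\|(\zeta+\cM)v\|_2 .
\end{equation}

(iii) The equation $\cL_0v=0$ on $\pm x>0$ has bounded solutions with arbitrary jumps $[v],[v_x]$ at $0$. A bounded solution of $\cM v=0$ on $\bR$ whose limits at $\pm\infty$ have no incoming components is zero.
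\end{prop}

Parts (i) and (ii) are weakened and rescaled forms of the maximal $L^2$ estimates of \cite{GMWZ3}. They extend to the present class of shocks by \cite[Remark 1.17, Theorem 1.20 and section 7]{GMWZ7}. Those papers linearize about a higher order approximation. This changes $f$ by $O(\eps)(v,\nabla v,\nabla^2v,p)$ in $L^2$, which is absorbed for $\gamma_0$ large, $\nabla^2v$ being estimated as in Lemma \ref{lin} below. By Plancherel's theorem, (ii) gives \eqref{E} for $\eps=0$ and each $y$.

The first statement in (iii) is strong transversality \cite[Proposition 3.6, Corollary 5.3]{GMWZ7}. For the second, the limits of $v$ and the speed $-\ell\cdot v(0)$ satisfy the linearized jump conditions \cite[Proposition 3.12]{GMWZ7}. They vanish by the Lopatinski condition, and then $v=0$ by transversality \cite[Theorem 5.2]{GMWZ7}.

\begin{lem}\label{ode}
(a) $\cL_0$ has a right inverse $\cT$ on $\bR$, smooth in $q$, which together with its $q$-derivatives satisfies
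\[
\|\cT g\|_{W^{1,\infty}}\le C\|g\|_1,\qquad
\|\jx\D_x\cT g\|_{H^1}+\|\cT(xg_x)\|_\infty\le C\|\jx^2g\|_2 .
\]
(b) Let $\Pi^{in}_\pm$ be the incoming projectors of $\cA_d(u_\pm)$. Uniformly for large $X$,
\[
\|v\|_{L^\infty(-X,X)}\le C\|\cM v\|_{L^1(-X,X)}+C\sum_\pm\big(|\Pi_\pm^{in}v(\pm X)|+|v_x(\pm X)|\big).
\]
\end{lem}

\begin{proof}
\textbf{1.} We use the conjugation of \cite[section 3.2.1]{GMWZ7}. On each half-line, with $P=b^{-1}\cA_d(u_\pm)$, a substitution
\[
(v,v_x)=(v_H+P^{-1}v_P,\ v_P)+O(e^{-c|x|})(v_H,v_P)
\]
turns $\cL_0v=g$ into $v_H'=O(1)g$, $v_P'=Pv_P+O(1)g$. Integrate the first equation from $0$, solve the second by its exponential dichotomy, and remove the jumps using (iii). Patch in $q$ by a partition of unity. The bounds on $\cT g$ follow from Young's inequality. The kernel $\cT(x,x')$ is bounded and Lipschitz in $x'$ on each half-line, so integration by parts bounds $\cT(xg_x)$.

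\textbf{2.} Subtracting $\cT\cM v$, corrected by a multiple of $W'$ so that its value at $0$ is orthogonal to $\ell$, we may assume $\cM v=0$. The equation $\cL_0v=W'$ has an exponentially decaying solution on each half-line. So $v$ is parametrized by $\ell\cdot v(0)$, the constants $v_H$, the decaying parts of $v_P$ at $0$, and the growing parts of $v_P$ at $\pm X$. These parameters bound $v$ uniformly.

If (b) fails, there is a sequence with $X\to\infty$ and parameters of norm one for which the right side tends to zero. Since $v_x(\pm X)\to0$, the growing parts tend to zero, and hence so do the incoming parts of $v_H$. A subsequence converges to a nonzero solution excluded by (iii).
\end{proof}

\subsection{Outgoing surfaces and tangent vector fields}

Extend $U_\pm$ smoothly across the front. For each outgoing eigenvalue solve the eikonal equation, in the original variables and near the initial front, with data $x_d-\psi(0,y)$. Let $\xi_i$ be the solution divided by $\eps$. For bounded $x/t$,
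\[
\xi_i/t=x/t-\lambda_i^0(y)+O(\eps t)
\]
is a smooth function of $(x/t,y,\eps t)$. The numbers $0,\lambda_i^0(y)$ are distinct. Choose constants $0,c_i$ in the same order. For $T$ small there is a smooth function $\sigma$ of $(x/t,y,\eps t)$, with $t\sigma_x\ge c>0$, such that
\[
\sigma=x/t\ \text{ for $|x/t|$ small or large},\qquad \sigma=c_i+\xi_i/t\ \text{ for }|\sigma-c_i|\le2c .
\]
Let $\Gamma_i$ be the cone $|\sigma-c_i|\le c$, and let $\chi_i=\chi((\sigma-c_i)/c)$.

Let $Z_0,Z_1,\dots,Z_{d-1},\D_\sigma$ be the coordinate fields of $(\log t,y,\sigma)$. Near $x=0$ we have $Z_0=S:=t\D_t+x\D_x$ and $Z_j=\D_{y_j}$. Everywhere $[Z,\nabla]=O(1)\nabla$, and
\[
D_j=\eps Z_j+\nu_j\D_x\quad(j<d),\qquad \nu=(\nu_1,\dots,\nu_{d-1},1)=(-\nabla_y\psi,1)+O(\eps t).
\]
Put $\cA=A(U,\nu)-\psi_t$, and extend the notation $b$ by $b=|\nu|^2$. Let $\lambda_j,\Pi_j$ be the eigenvalues and projectors of $\cA$ on either side of the front. The $t$ and $x$ derivatives of all these are $O(\eps)$. For $|x|\ge2$,
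\begin{equation}\label{outer}
\cL=\D_t+\cA\D_x-b\D_x^2+\eps\sum_{j<d}A_j(U)Z_j+O(\eps)(1,\nabla,\nabla Z)+O(e^{-c|x|})(1,\nabla).
\end{equation}
Define $\cB=t(\sigma_t+\sigma_x\cA)$, so that $t(\D_t+\cA\D_x)=Z_0+\cB\D_\sigma$. In $\Gamma_i$ the eikonal equation reads $(\D_t+\lambda_i\D_x)\xi_i=0$. Therefore
\begin{equation}\label{Bmat}
\cB\Pi_i=(c_i-\sigma)\Pi_i\ \text{ in }\Gamma_i,\qquad |\cB\Pi_je|\ge c'\langle\sigma\rangle|\Pi_je|\ \text{ in all other cases}.
\end{equation}

We commute with $\cZ_j=Z_j-\sum_i\chi_i(Z_j\Pi_i)$, and write $\cZ^\alpha$ for ordered products, $\alpha=(\alpha_0,\alpha')$. In $\Gamma_i$ the $\cZ_j$ preserve sections of the range of $\Pi_i$. By \eqref{Bmat} their iterated commutators with $\cB$ vanish on that range, and so are bounded left multiples of $\cB$. Hence
\begin{equation}\label{comm}
[\cZ^\alpha,Z_0+\cB\D_\sigma]=\sum_{\beta<\alpha}B_{\alpha\beta}\,\cB\D_\sigma\cZ^\beta+\sum_{|\beta|<|\alpha|}O(1)\cZ^\beta,\qquad B_{\alpha\beta}=O(1).
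\end{equation}
Moreover $B_{\alpha\beta}=O(\eps t)$ if $\beta=(\alpha_0-1,\alpha')$, because $Z_0\cB=O(\eps t\langle\sigma\rangle)$ and $\chi_iZ_0\Pi_i=O(\eps t)$.

\section{Conormal estimates}\label{s3}

Fix smooth masses with $|M(y)|\le K$, and set
\[
\theta_i=\chi_i\,t^{-1/2}\Theta_i(\xi_i/\sqrt t;y,M_i(y)),\qquad\theta=\sum\theta_i,\qquad w=v-\theta .
\]
All $Z$-derivatives of $\theta_i$ obey Gaussian bounds of the same form as $\theta_i$. Constants $C_K$ depend only on the shock and on $K$. For $\eps$ small, $t^{1/2}|\theta|+t|\nabla\theta|\le C_K$. With $\varpi_t=\min(\jx,t^{1/4})$, our main a priori bound is
\begin{equation}\label{B}
\|w\|_\infty+\|\varpi_t\nabla w\|_2+\|\nabla^2w\|_2+|\nabla'\phi|\le\delta t^{-1/2}\quad\text{for all }y.
\end{equation}

For a time interval $I$, let $\|\cdot\|_I$ be the supremum over unit cubes $\mathcal O\subset\bR^{d-1}$ of the norm in $L^2(I\times\mathcal O\times\bR)$. Define $|\cdot|_I$ likewise for functions of $(t,y)$. Set
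\[
\cN^\flat(I)=\|t^{-1/2}v\|_I+|t^{-1}\phi|_I,\qquad
\cN(I)=\cN^\flat(I)+\|(\nabla v,\nabla^2v)\|_I+|(v|_{x=0},\phi_t,\nabla'\phi,\nabla'^2\phi)|_I .
\]
In this section $J=[s/2,2s]$, and unlabelled norms are taken over $J$.

\subsection{The linearized problem on a dyadic interval}

Commutators with the profile are too large to be put in the term $f$ of \eqref{E}. We measure such localized sources by
\[
G_\varrho(g)=\varrho^{-1}[g]+\varrho\big([Sg]+s[\nabla'g]\big),\qquad[g]=\|\jx^2g\|,\qquad s^{-1/2}\le\varrho\le1 .
\]

\begin{lem}\label{lin}
Let $t^{1/2}|a|+t|a_0|\le C_K$, let $s$ be large, and suppose that on $J$
\[
(\cL+a\cdot\nabla+a_0)v-\cL_1p=f+g,\qquad p_0+\ell\cdot v|_{x=0}=h .
\]
Then for $\varrho_0,\varrho\in[s^{-1/2},1]$,
\[
\cN([s,2s])\le C_K\Big(\varrho_0^{-1}\cN^\flat([s/2,s])+(\varrho_0+\eps s)\cN(J)+s^{1/2}\|f\|+|h|+G_\varrho(g)\Big).
\]
Here $g$ may be a finite sum of terms, each with its own $\varrho$.
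\end{lem}

\begin{proof}
We first suppose that all functions vanish near $t=s/2$, use global $L^2$ norms in $y$, and prove
\begin{equation}\label{zero}
\cN(J)\le C_K\big(s^{1/2}\|f\|+|h|+G_\varrho(g)\big).
\end{equation}

\textbf{1. The case $g=h=0$.} Apply \eqref{E} with $\gamma s$ equal to a constant, large enough to absorb $a$ and $a_0$. The remaining terms of $\cN$ follow from $L^2$ maximal regularity for $\D_t-\eps^2\Delta_y$ and for $\D_t-\psi_t\D_x-\sum D_j^2$. The latter is the heat operator in the unflattened coordinates.

\textbf{2. Removing $h$.} Solve $(\D_t-\eps^2\Delta_y+|\ell|^2)\phi_1=h$. Then $\phi_1$, $\D_t\phi_1$, $\nabla'\phi_1$ and $\nabla'^2\phi_1$ are bounded in $L^2$ by $C|h|$. The pair $(\phi_1u^a_x,\phi_1)$ satisfies the condition at $x=0$ with right side $h$. It is an infinitesimal shift of the front, so it satisfies $\cL v-\cL_1p=-\phi_1r_x$. This has norm $O(\eps|h|)$, and we subtract the pair.

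\textbf{3. Removing $g$.} Mollify $g$ in $y$ at scale $\eps$. The error is at most $C[\nabla'g]$ and is put in $f$. Afterwards $[\nabla'^2g]$ is bounded by $C$ times the original $[\nabla'g]$. Set $v_1=\chi(x/L)\cT g$ with $L=\varrho^2s\ge1$. We have
\[
t\D_t\cT g=\cT Sg-\cT(xg_x)+O(\eps t)(\D_q\cT)g.
\]
So \eqref{inner} and Lemma \ref{ode}(a) give
\[
\|\cL v_1-g\|\le CL^{-1/2}[g]+CL^{1/2}\big(s^{-1}[g]+s^{-1}[Sg]+[\nabla'g]\big)\le Cs^{-1/2}G_\varrho(g).
\]
The norm $\cN$ of $(v_1,0)$ is also at most $CG_\varrho(g)$. Subtracting $v_1$ proves \eqref{zero}.

\textbf{4. Localization.} Multiply $(v,\phi)$ by a cutoff in $y$ of unit scale, and by a cutoff $\tilde\chi(t)$ that vanishes near $s/2$ and equals $1$ on $[s,2s]$. The time cutoff adds $\tilde\chi'v$ to $f$, $\tilde\chi'\phi$ to $h$, and $-\tilde\chi'\phi u_x^a$ to the source. We put the slow part of the last term in $f$. Its layer part has $G_{\varrho_0}\le C\varrho_0^{-1}\cN^\flat([s/2,s])+C\varrho_0\cN(J)$. The $y$ cutoff produces $O(\eps)(v,\nabla v)$, and changes $p$ by $O(\eps)(\phi,\nabla'\phi)$. We treat the layer term $O(\eps e^{-c|x|})\phi$ with $\varrho=1$, and put the rest in $f$ and $h$. These contribute at most $C\eps s\,\cN(J)$.
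\end{proof}

\subsection{A growth rate independent of the order}

Let $\cN_k(I)$ be the sum over $|\alpha|\le k$ of $\mu^{|\alpha'|}$ times the norm $\cN(I)$ of $(\cZ^\alpha v,Z^\alpha\phi)$. The weight $\mu>0$ is chosen below. Write $\cN_k(s)=\cN_k([s/2,s])$ and $R=\log^2s$.

\begin{prop}\label{high}
There is $n_*\ge1$, depending only on the shock and $K$, with the following property. For each $m$ there are $\mu,\delta_0>0$, and then for each smooth $M$ with $|M|\le K$ there are $t_\sharp,T_*,C$, such that the following holds for small $\eps$. Let $(v,\phi)$ solve \eqref{front}, \eqref{eq} and satisfy \eqref{B} with $\delta\le\delta_0$ on a subinterval of $[t_\sharp,T_*/\eps]$. Then within this subinterval, for $k\le m$ and $s/s'\in2^{\mathbb N}$,
\begin{align}
\cN_k(s)&\le C(s/s')^{n_*}R^{7k}\big(\cN_k(s')+s'^{-1/4}\big),\label{h1}\\
\cN_0(2s)&\le\tfrac19\cN_0(s)+C\cN^\flat([s/2,s])+Cs^{-1/4}.\label{h2}
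\end{align}
For $|\beta|<k$, with norms over $t\in[s/2,s]$ and $|x|\ge(m+2)R$,
\begin{equation}\label{h3}
s^{1/2}\|\D_x^2\cZ^\beta v\|+s^{-1/2}\|\cB\D_\sigma\cZ^\beta v\|\le CR\big(\cN_k(s)+s^{-1/4}\big).
\end{equation}
\end{prop}

\begin{proof}
We apply $t^{-1}\cZ^\alpha t$, $|\alpha|\le k$, to the equations and use Lemma \ref{lin}. In this proof $\cN_k=\cN_k(J)$ and $\cN_{-1}=0$. We write $o(1)$ for quantities that tend to zero as $t_\sharp\to\infty$ and $T_*\to0$.

\textbf{1. Nonlinear terms.} We use the Gagliardo--Nirenberg inequality
\[
\|Z^jF\|_{L^{2k/j}}\le C\|F\|_{L^\infty}^{1-j/k}\|F\|_{H^k}^{j/k}
\]
on unit cells in $(\log t,y)$, for $F$ valued in a Banach space of functions of $\sigma$. It follows by applying the pointwise maximal function inequality of \cite{MS} to linear functionals of $F$. With H\"older's inequality it gives the usual product and composition estimates: one factor carries $k$ derivatives, and the others are taken in $L^\infty$ of $(t,y)$.

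In the first term of \eqref{Q} write, schematically,
\[
v\nabla v=(\theta\nabla v+v\nabla\theta)+w\nabla w-\theta\nabla\theta .
\]
The parenthesis defines $a\cdot\nabla v+a_0v$. Its commutators contribute $C\cN_{k-1}$ to $s^{1/2}\|f\|$. The last term contributes $Cs^{-1/4}$.

For $w\nabla w$, split the line into the pieces $|s\sigma|\le1$, $|s\sigma|\sim2^n\le s^{1/2}$, and $|s\sigma|\ge s^{1/2}$. Assign $n=0$ to the first piece and $2^n\sim s^{1/2}$ to the last. On the $n$-th piece any function $F$ satisfies
\[
|F|\le C2^{n/2}\big(|F(0)|+\|F_x\|_2+s^{-1/2}\|F\|_2\big),
\]
and by \eqref{B} the $L^2_x$ norm of $\nabla w$ there is at most $C\delta s^{-1/2}(2^{-n}+s^{-1/4})$. Apply the product estimate on each piece, with $w$ valued in $L^\infty$ and $\nabla w$ in $L^2$. Since $\sum2^{n/2}(2^{-n}+s^{-1/4})\le C$, the contribution is at most $C_{m,\mu}\delta\cN_k+Cs^{-1/4}$. The constant $C_{m,\mu}$ does not depend on $M$.

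The same splitting treats the last type in \eqref{Q}. Indeed $\theta=0$ except on the last piece, where $\nabla u^a$ and $\nabla^2u^a$ are $O(s^{-1/2})$ in $L^2_x$. The other types need no splitting. For them use $\|F\|_\infty\le Cs^{1/4}(\|F_x\|_2+s^{-1/2}\|F\|_2)$ and
\[
|v|\le C_Kt^{-1/2},\qquad |p|+\|(\nabla v,\nabla^2v)\|_2\le(C_K\delta+o(1))t^{-1/2}.
\]
In all, $Q$ contributes to $s^{1/2}\|f\|$ at most
\begin{equation}\label{nl}
(C_{m,\mu}\delta+o(1))\cN_k+C\cN_{k-1}+Cs^{-1/4}.
\end{equation}
The residual $r$ contributes $Cs^{-1/2}$, its layer part being treated as $g$ with $\varrho=1$.

\textbf{2. Commutators near the front.} The commutator at $x=0$ has $|h|\le C\cN_{k-1}$. Let $g$ be the interior commutator multiplied by $\chi(x/((m+2)R))$. It is a combination of
\[
(1,\nabla,\nabla^2)Z^\beta v\quad\text{and}\quad(\D_t,\nabla',\nabla'^2)Z^\beta\phi,\qquad|\beta|<k,
\]
with coefficients whose $Z$-derivatives are bounded. As $\eps s\le1$, we get $[g]\le CR^3\cN_{k-1}$ and $[Sg]+s[\nabla'g]\le CR^3\cN_k$. With $\varrho=R^{-4}$ this gives $G_\varrho(g)\le CR^7\cN_{k-1}+o(1)\cN_k$.

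\textbf{3. Normal derivatives away from the front.} Put $v^\beta=\cZ^\beta v$ and $F_\beta=(\D_t+\cA\D_x-b\D_x^2)v^\beta$. Let
\[
\cD_l=s^{1/2}\sum_{|\beta|\le l}\Big(\|1_{|x|\ge(l+1)R}F_\beta\|+\|1_{|x|\ge(l+2)R}v^\beta_{xx}\|\Big),\qquad\cD_{-1}=0.
\]
We claim that for $l<m$
\begin{equation}\label{Dl}
\cD_l\le C\big(R\cN_l+(R^{-1}+\eps s)\cN_{l+1}+s^{-1/4}\big).
\end{equation}
By the definition of $\cB$,
\begin{equation}\label{normal}
t^{-1}\cB\D_\sigma v^\beta-bv^\beta_{xx}=F_\beta-t^{-1}Z_0v^\beta .
\end{equation}
Use this for lower order indices in \eqref{comm}. With \eqref{outer} and \eqref{nl}, it bounds the first part of $\cD_l$ by $C(\cD_{l-1}+\cN_l+\eps s\cN_{l+1}+s^{-1/4})$.

For the second part, fix $(t,y)$ and consider $x\ge x_0=(l+2)R$; the other side is similar. Equation \eqref{normal} is an ODE for $v^\beta_x$ with matrix $\cB/(t\sigma_x)$. On $|x-x_0|\le R$ this matrix is close to $\cA_d(u_+)$, so there is an exponential dichotomy, and
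\[
|v^\beta_x(x_0)|\le C\|F_\beta\|_{L^2(x\ge x_0-R)}+Ct^{-1}\sup_{|x-x_0|\le R}|Z_0v^\beta|+Ce^{-cR}\|v_x^\beta\|_{H^1}.
\]
Now multiply \eqref{normal} by $Hv^\beta_{xx}$, where $H=\sum\Pi_j^*\Pi_j$, and integrate over $x\ge x_0$. The matrix $H\cB/(t\sigma_x)$ is symmetric and its $x$ derivative is $O(1/t)$. Integrating by parts in the first and last terms, we get
\[
\|v_{xx}^\beta\|_2^2\le C\Big(\|F_\beta\|_2^2+t^{-1}\|v^\beta_x\|_2\,\|(v_x^\beta,\D_xZ_0v^\beta,\eps Z_0v^\beta)\|_2+|(v^\beta_x,t^{-1}Z_0v^\beta)(x_0)|^2\Big),
\]
with norms over $x\ge x_0$. Integrate in $(t,y)$ and use $(\cN_l\cN_{l+1})^{1/2}\le R\cN_l+R^{-1}\cN_{l+1}$. This proves \eqref{Dl} by induction. The same argument on $[s/2,s]$, with \eqref{normal}, proves \eqref{h3}.

\textbf{4. Commutators away from the front.} Let $|x|\ge(m+2)R$. Insert \eqref{normal} in \eqref{comm}. By \eqref{outer}, all commutator terms contribute at most
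\[
C\cD_{k-1}+C\cN_{k-1}+o(1)\cN_k
\]
to $s^{1/2}\|f\|$, except for $t^{-1}B_{\alpha\beta}Z_0v^\beta$ with $|\beta|=|\alpha|-1$. If $\beta'=\alpha'$, then $B_{\alpha\beta}=O(\eps t)$. Otherwise $Z_0v^\beta$ has one $y$ derivative fewer than $v^\alpha$, and the weights gain a factor $\mu$. So in the weighted sum these terms contribute $(C_m\mu+o(1))\cN_k+C\cN_{k-1}$.

\textbf{5. Conclusion.} Choose $\varrho_0$ small depending only on $K$. Then choose $\mu$, then $\delta_0$, and finally $t_\sharp$ and $T_*$, so that the total coefficient of $\cN_k(J)$ in Lemma \ref{lin} is at most $1/10$. We obtain
\[
\cN_k(2s)\le C_K\cN_k(s)+CR^7\big(\cN_{k-1}(s)+\cN_{k-1}(2s)\big)+Cs^{-1/4},
\]
with $C_K\ge1$ independent of $m$, and for $k=0$ the more precise \eqref{h2}. Induction on $k$ gives \eqref{h1} with $2^{n_*}=2C_K$.
\end{proof}

\section{Comparison with the diffusion waves}\label{s4}

Given $K$, fix
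\[
m_0=d+3,\qquad\kappa=\frac1{100(8n_*+4)},\qquad m\ge\frac{2(n_*+2)m_0}{\kappa},\qquad t_1=\eps^{-1/(1+8\kappa)} .
\]
Thus $\eps t\le t^{-8\kappa}$ for $t\le t_1$, and $t/t_1\le t^{8\kappa}\le t^{0.01}$ for $t_1\le t\le1/\eps$. Along with \eqref{B} we propagate
\begin{equation}\label{B'}
\|w\|_2\le t^{-1/4},\qquad|\phi|\le t^{1/4}\qquad\text{for }t\le t_1 .
\end{equation}
We use the convex function $\eta(w)=(|w|^2+\eps)^{1/2}-\eps^{1/2}$. It satisfies
\begin{equation}\label{eta}
|w|^2=\eta^2+2\eps^{1/2}\eta,\qquad|\eta'|^2\le\min(1,2\eps^{-1/2}\eta),\qquad0\le w\cdot\eta'-\eta\le\min(\eta,\eps^{1/4}\eta^{1/2}),
\end{equation}
as well as $\eta\le\min(|w|,\eps^{-1/2}|w|^2)$ and $\eta(2w)\le4\eta(w)$.

\begin{prop}\label{long}
Given $K$ and $0<\delta\le\delta_0$, there is $\delta_1>0$ with the following property. For each smooth $M$ with $|M|\le K$, each $t_a\ge t_\sharp$ and each $E$, there are $t_0\ge4t_a$ and $T,\eps_0>0$ as follows. Let $0\le\eps\le\eps_0$. Suppose that the solution of \eqref{sys}, \eqref{data}, \eqref{front} satisfies \eqref{B} and \eqref{B'} on $[t_a,2t_0]$ with right sides halved, and that
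\[
\cN_m(s)\le E\ \text{ for }2t_a\le s\le4t_a,\qquad\sup_y\int\eta(w(t_0))\,dx\le\delta_1 .
\]
Then it extends to $t\le T/\eps$, where it satisfies \eqref{B}, \eqref{B'} and \eqref{T} below.
\end{prop}

\begin{proof}
Assume \eqref{B} and \eqref{B'} up to a time $t_*\le T/\eps$. We show that they hold on $[2t_0,t_*]$ with right sides halved. Since \eqref{B} keeps $u$ in a compact subset of $\cU^*$, the Proposition then follows by continuation (Lemma \ref{finite}). Constants $C$ may depend on $M,t_a,E$, but not on $t_0,T,\eps,t_*$. We write $o(1)$ for quantities that tend to zero as $t_0\to\infty$ and $T\to0$.

\textbf{1. Bounds with a small loss.} For $s\le t_1$, \eqref{h2} and \eqref{B'} give $\cN_0(s)\le Cs^{-1/4}$, while \eqref{h1} gives $\cN_m(s)\le Cs^{n_*+1}$. The $\cN_k$ are equivalent to Hilbert space valued Sobolev norms in $(\log t,y)$. By interpolation, $\cN_{m_0}(s)\le Cs^{-1/4+\kappa/2}$ for $s\le t_1$. For $s\ge t_1$, apply \eqref{h1} with $s'\in[t_1/2,t_1]$ to get $\cN_{m_0}(s)\le Cs^{-1/4+(8n_*+3)\kappa}$.

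Let $\kappa'=\kappa$ for $t\le t_1$, and $\kappa'=0.01$ for $t>t_1$. Let $X=\log^3t$ and $\Omega=\{|x|\ge X\}$. Sobolev embedding in $(\log t,y)$ and \eqref{h3} give, for $t\ge t_0$, all $y$ and $|\alpha|\le1$,
\begin{equation}\label{T}
\begin{split}
&\|\cZ^\alpha v\|_2\le Ct^{-1/4+\kappa'},\qquad|(\phi,\D_y\phi,\D_y^2\phi)|\le Ct^{1/4+\kappa'},\\
&\|\nabla\cZ^\alpha v\|_2+\|\nabla^2v\|_2+|\cZ^\alpha v|_{x=0}|+|p|\le Ct^{-3/4+\kappa'},\\
&\|v_{xx}\|_{L^2(\Omega)}+\|\cB\D_x\cZ^\alpha v\|_{L^2(\Omega)}\le Ct^{-5/4+\kappa'} .
\end{split}
\end{equation}
Put $v_j=\Pi_jv$. We record four consequences of \eqref{T} and \eqref{Bmat}.

(a) $\D_xv_j$ is $O(t^{-5/4+\kappa'})$ in $L^2(\Omega)$ for incoming $j$, and in $L^2(\Omega\setminus\Gamma_j)$ for outgoing $j$.

(b) In $\Gamma_i$ we have $|(1-\Pi_i)\cZ^\alpha v|\le Ct^{-3/4+\kappa'}$, by Sobolev's inequality in $x$.

(c) $\|v_x\|_{L^1(\Omega)}\le Ct^{-1/2+\kappa'}$, by Cauchy--Schwarz with the weight $t^{1/2}+t\min_i|\sigma-c_i|$.

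(d) $|\cZ^\alpha v|\le CXt^{-3/4+\kappa'}$ for $|x|\le X+1$, and $|v_x|\le Ct^{-5/4+\kappa'}$ for $X\le|x|\le X+1$.

\textbf{2. Decoupling for $t\le t_1$.} Call $F$ \emph{negligible} if $F=F_1+F_2$ with
\[
\|F_1\|_{L^1(\Omega)}\le Ct^{-1-\kappa},\qquad\|F_2\|_{L^2(\Omega)}\le C\eps^{1/4}t^{-1-\kappa}.
\]
Layer parts are negligible on $\Omega$. In \eqref{eq} and \eqref{outer}, the terms with a factor $\eps$ are of type $F_2$. They include the slow parts of $r$ and $\cL_1p$, and $p'\nabla^2v$. The largest is the slow part of $\cL_1p$, whose $L^2$ norm is at most $C\eps^{1/4}(\eps t)^{1/4}t^{-1+\kappa}$.

The terms $pv_x$, $v^2v_x$, $|v_x|^2$ and $|v_j||\D_xv_k|$, $j\ne k$, are $O(t^{-5/4+2\kappa})$ in $L^1(\Omega)$. For the last one use (b) and (c) in $\Gamma_k$, and (a) elsewhere. By (H2), modulo negligible terms,
\[
(\D_t+\lambda_j\D_x-b\D_x^2)v_j+\sum_k\D_xq_{jk}\equiv0,\qquad q_{jk}=\tfrac12\Pi_j\mathsf Q(v_k,v_k),
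\]
where $j,k$ run over the eigenvalues on one side of the front. It follows that $(\D_t+\lambda_k\D_x-b\D_x^2)q_{jk}\equiv0$. So $n_j=v_j+\sum_{k\ne j}q_{jk}/(\lambda_j-\lambda_k)$ satisfies
\begin{equation}\label{nj}
(\D_t+\lambda_j\D_x-b\D_x^2)n_j+\tfrac12\D_x\big((d_u\lambda_j\cdot n_j)n_j\big)\equiv0 .
\end{equation}

By \eqref{burg} and the eikonal equation, $\Pi_i\theta_i$ satisfies \eqref{nj} with a Gaussian error of amplitude $O(\eps t^{-1/2})$. This is negligible. Set $\theta_j=0$ for incoming $j$, and let
\[
w_j=n_j-\Pi_j\theta_j,\qquad a_j=\tfrac12d_u\lambda_j\cdot(n_j+\Pi_j\theta_j).
\]
Either the range of $\Pi_j$ is a line, or $d_u\lambda_j$ vanishes on it. In both cases
\begin{equation}\label{wj}
\D_tw_j+\D_x((\lambda_j+a_j)w_j)-\D_x(b\D_xw_j)\equiv0 .
\end{equation}

\textbf{3. The functional for $t\le t_1$.} Fix $y$. Let $\cG_j=\int\eta(w_j)\,dx$ over the relevant half of $\Omega$, and let $e_j$ be the value of $\eta(w_j)$ at its endpoint. Multiply \eqref{wj} by $\eta'(w_j)$; when $\eps=0$, use Kato's inequality.

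By \eqref{eta}, a negligible term contributes at most $Ct^{-1-\kappa}(1+\cG_j)$. So does $\D_x(\lambda_j+a_j)(w_j\cdot\eta'-\eta)$, because $\eps^{1/4}\|\D_xa_j\|_2\le Ct^{-1-\kappa}$. The viscous flux at $\pm X$ is bounded by (d). Therefore
\begin{equation}\label{Gj}
\cG_j'\le Ct^{-1-\kappa}(1+\cG_j)+\begin{cases}-ce_j,&j\text{ incoming},\\ c^{-1}e_j,&j\text{ outgoing},\end{cases}
\end{equation}
where $c$ depends only on the shock.

On $|x|\le X$ write $v_t=t^{-1}(Z_0v-xv_x)$. Then \eqref{eq}, \eqref{inner}, \eqref{T} and (d) give
\[
\|\cM v\|_{L^1(-X,X)}\le C|p'|+CX^4(t^{-3/2+2\kappa}+\eps)\le C|p'|+Ct^{-1-\kappa}.
\]
Also $\eta(p')\le C\eps^{3/2}t^{1/2+2\kappa}\le Ct^{-1-\kappa}$. At $\pm X$ we have $w_j=v_j+O(|v|^2)$, and the $\Pi_j$ are within $O(\eps X)$ of the projectors of $\cA_d(u_\pm)$. So Lemma \ref{ode}(b) yields
\begin{equation}\label{reflect}
\eta(v|_{x=0})+\sum_{out}e_j\le C_K\sum_{in}e_j+Ct^{-1-\kappa}.
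\end{equation}
Let $\cG=\sum_{out}\cG_j+\Lambda\sum_{in}\cG_j$, with $\Lambda=C_K$ large. Then
\[
\cG'+\eta(v|_{x=0})+\sum e_j\le Ct^{-1-\kappa}(1+\cG).
\]
Since $w_j=\Pi_jw+O(|v|^2+\eps t|\theta|)$, we have $\cG(t_0)\le C_K\delta_1+o(1)$. For $t_0$ large and $T$ small we conclude that
\begin{equation}\label{G}
\cG(t)+\int_{t_0}^t\Big(\eta(v|_{x=0})+\sum e_j\Big)dt'\le C_K\delta_1,\qquad t\le t_1.
\end{equation}

This improves \eqref{B'}. By \eqref{eta} and \eqref{B}, $\|w_j\|_{L^2(\Omega)}^2\le C_Kt^{-1/2}\cG$. With (d) this gives $\|w\|_2\le(C_K\delta_1^{1/2}+o(1))t^{-1/4}$. Next, $\phi_t=-\ell\cdot v|_{x=0}+\eps^2\Delta_y\phi$. So \eqref{eta}, \eqref{T} and \eqref{G} give
\[
|\phi(t)-\phi(t_0)|\le C+C\eps^{1/4}t^{1/2}=o(1)t^{1/4}.
\]
As $|\phi(t_0)|\le\frac12t_0^{1/4}$, we get $|\phi|\le\frac12t^{1/4}$ for $t\ge2t_0$.

\textbf{4. The equation along rays.} Fix $i$ and allow all $t\in[t_0,t_*]$. In the window $|\xi_i|\le2t^{0.6}$ use the coordinates $(t,y,\xi=\xi_i)$. In them $\D_t+\lambda_i\D_x$ becomes $\D_t$, and $Z_j$ becomes $\D_{y_j}$. Apply $\Pi_i$ to \eqref{eq}, using \eqref{outer}. By (H1), $\Pi_iA_j(U)\Pi_i$ is a scalar multiple $\mathsf a_j\Pi_i$. Freeze $\mathsf a$ and $\mathsf b=b\xi_x^2$ at $\xi=0$, and subtract the equation of $\Pi_i\theta_i$. For $\tilde w=\Pi_iw$ we find
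\begin{equation}\label{ray}
(\D_t+\eps\mathsf a\cdot\D_y)\tilde w+\D_\xi(\tilde a\tilde w)-\mathsf b\D_\xi^2\tilde w=O(\eps)\tilde w+F+F',
\end{equation}
where $\tilde a=\frac12\xi_x\,d_u\lambda_i\cdot\Pi_i(v+\theta)$. By \eqref{B}, in the window $|\tilde a|\le C_Kt^{-1/2}$ and $\|\D_\xi\tilde a\|_2\le C_Kt^{-3/4}$. The term $F'$ comes from $\theta_i$ and is Gaussian of amplitude $O(\eps t^{-1/2})$.

The term $F$ consists of the following, with the $L^2$ bounds in the window given by \eqref{T}, (a), (b) and $\eps\le1/t$:
\[
\begin{array}{ll}
\eps(1-\Pi_i)\cZ^\alpha v\ \ (|\alpha|\le1),\quad\cL_1p,\quad r,\quad\eps(v,p)^2&O(t^{-1.44}),\\[2pt]
|(1-\Pi_i)v||v_x|,\quad p(\nabla v,\nabla^2v)&O(t^{-1.48}),\\[2pt]
\text{the freezing errors }\eps\xi v_{xx},\quad\eps^2\xi Zv&O(t^{-1.64}),\\[2pt]
|v||\D_x(1-\Pi_i)v|,\quad v^2\nabla v,\quad\eps(\nabla v,\nabla Zv,vZv)&O(t^{-1.74}).
\end{array}
\]
Hence $\|F\|_2\le Ct^{-1.44}$ and $\|F\|_1\le Ct^{-1.14}$ there. Along each ray $\dot y=\eps\mathsf a$, \eqref{ray} is an equation in $(t,\xi)$ alone. We claim that
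\begin{equation}\label{win}
\int_{|\xi|\le t^{0.59}}\eta(\tilde w)\,d\xi\le C_K\delta_1 .
\end{equation}
For $t\le t_1$ this follows from \eqref{G}, even on the whole window, since $|\tilde w-w_i|\le Ct^{-1.48}$ by (b). For $t\ge t_1$ let $\cH=\int\chi(\xi/t_1^{0.6})\eta(\tilde w)\,d\xi$ along a ray. Derivatives of the cutoff contribute to $\cH'$ at most
\[
Ct^{-1/2}t_1^{-0.6}\,t_1^{0.3}\|\tilde w\|_2\le Ct^{-1.03}.
\]
Using \eqref{eta} as before,
\[
\cH'\le C\big(\eps+\eps^{1/4}t^{-3/4}+t^{-1.03}\big)(1+\cH).
\]
The coefficient has integral $o(1)$ over $[t_1,T/\eps]$, provided $\eps_0$ is so small that $t_1\ge2t_0$. Since $t_1^{0.6}\ge t^{0.59}$, this proves \eqref{win}.

\textbf{5. Improvement of \eqref{B}.} By \eqref{win}, \eqref{eta} and \eqref{B}, the $L^2$ norm of $\tilde w$ on $|\xi|\le t^{0.59}$ is at most $C_K\delta_1^{1/2}t^{-1/4}$. Fix $t\ge2t_0$ and a ray. On $[t/2,t]$ the function $\hat w=\chi(\xi/t^{0.57})\tilde w$ solves a heat equation whose source is at most $C_Kt^{-5/4}$ in $L^2$, by \eqref{ray} and \eqref{B}. Duhamel's formula on $[(1-\delta_1^{1/2})t,t]$ gives $\|\D_\xi\hat w(t)\|_2\le C_K\delta_1^{1/4}t^{-3/4}$. Hence also $\|\hat w(t)\|_\infty\le C_K\delta_1^{1/4}t^{-1/2}$.

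All the other contributions to \eqref{B} are $o(1)t^{-1/2}$. For $(1-\Pi_i)w$ in the window, use (a), (b) and $(1-\Pi_i)\theta_i=O(\eps t)\theta_i$. On the part of $\Omega$ where $|\sigma-c_i|\ge t^{-0.43}$ for all $i$, $\theta$ is exponentially small, and \eqref{T} gives $\|v_x\|_2\le Ct^{-0.81}$ and $|v|^2\le Ct^{-1.05}$. For $|x|\le X$, use (d) and $\varpi_t\le2X$. Finally $\nabla'w=\eps Zw+O(\eps t)w_x$, and $\nabla^2w$ and $\nabla'\phi$ are bounded by \eqref{T}.

So the left side of \eqref{B} is at most $(C_K\delta_1^{1/4}+o(1))t^{-1/2}$. Choose $\delta_1$ depending only on $K$ and $\delta$, then $t_0$ and $T$, and then $\eps_0$.
\end{proof}

\section{The initial layer}\label{s5}

\subsection{Bounded times}

\begin{lem}\label{finite}
The solution of \eqref{sys}, \eqref{data} continues as long as it stays in a compact subset of $\cU^*$. On bounded subintervals of $t\ge1$, all the functions
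\[
\jx^2\D_t^j\D_y^\alpha(\jx\D_x)^k(u-u^a)
\]
are then bounded. If $\ou$ exists on $[0,t_*]$ with values in such a set, then so does $u$ for small $\eps$, and the bounds are uniform in $\eps$. As $\eps\to0$, $u-u^a$ converges to $\ou-W$ in these seminorms with $\jx^{3/2}$ in place of $\jx^2$. For $\eps=0$, each seminorm tends to zero with finitely many of the seminorms \eqref{data} of $\ou_0-W$.
\end{lem}

\begin{proof}
The function $f=u-u^a$ solves a heat equation with source
\[
-\sum A_j(u^a+f)D_jf-\sum(A_j(u^a+f)-A_j(u^a))D_ju^a+r
\]
and data $\ou_0-W+O(\eps)\chi$. In our coordinates the heat propagator from $t'$ to $t$ is
\[
F\mapsto\int\mathsf G_{t-t'}(Y,x-x'+\Xi)\,F(y-\eps Y,x')\,dY\,dx',\qquad
\Xi=\frac{\psi(\eps t,y)-\psi(\eps t',y-\eps Y)}{\eps},
\]
where $\mathsf G$ is the heat kernel of $\bR^d$. The function $\Xi$ and its $y$ derivatives are $O(|Y|+t-t')$, and $\Xi$ is smooth up to $\eps=0$. So on bounded time intervals the propagator, and its iterated commutators with $\D_y$ and $x\D_x$, satisfy uniform Gaussian bounds. Applying $\nabla$ costs a factor $(t-t')^{-1/2}$.

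The source is affine in $\nabla f$. Picard iteration and Gronwall's inequality in the norm $\sup\jx^2(|f|+t^{1/2}|\nabla f|)$ therefore give existence, uniqueness and continuation. By induction they bound $\D_y^\alpha(x\D_x)^kf$ in the same norm, in terms of the data and $r$. For $t\ge1$, parabolic smoothing and the equation bound the $\D_x$ and $\D_t$ derivatives.

For the convergence, estimate the difference from the case $\eps=0$ in the same way, with weight $\jx^{3/2}$. Here we use $|u^a-W(x,q(0,y))|\le C(\eps\jx)^{1/2}$ and $|r|\le C\eps^{1/2}\jx^{-3/2}$. This also keeps $u$ in a compact set. Derivatives converge by interpolation.
\end{proof}

\subsection{From $L^1$ relaxation to pointwise bounds}

In the rest of this section $\eps=0$, and all estimates are uniform in $y$.

\begin{lem}\label{smooth}
If $v_t+\cM v=f$ on a time interval of length $s\ge1$, with zero initial data, then
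\[
\sup_t\big(\|v\|_\infty+\|\varpi_sv_x\|_2\big)\le Cs^{1/4}\|f\|_{L^2_{t,x}}.
\]
\end{lem}

\begin{proof}
Extend $f$ by zero. Split $v$ smoothly into parts supported in $\pm x\ge-1$, and diagonalize $\cA_d(u_\pm)$. Each component $\mathsf v$ solves
\[
\mathsf v_t+\lambda\mathsf v_x-b\mathsf v_{xx}=O(f)+g,\qquad\lambda\ne0,\qquad g=O(e^{-c|x|})(v,v_x,v|_{x=0}).
\]
Write $g=g_1+\D_tg_1$, where $g_1=(1+\D_t)^{-1}g$. Apply \eqref{planar} with $\gamma=1/s$. Since $|\zeta|\le C\rho|1+\zeta|$ and $\int|1+\zeta|^{-2}\rho^{-2}d\omega\le Cs^{1/2}$,
\[
\|\jx\D_tg_1\|_{L^2_{t,x}}\le C\|f\|,\qquad\|\jx\sup_t|g_1|\,\|_2\le Cs^{1/4}\|f\| .
\]
By the energy method, the part of $\mathsf v$ due to $O(f)+\D_tg_1$ satisfies $s^{-1/2}\|\mathsf v\|_2+\|\mathsf v_x\|_2\le C\|f\|$. This suffices.

For the part due to $g_1$, note that the fundamental solution $\mathsf k\ge0$ has $\int\mathsf k\,dx=1$ and $\int\mathsf k\,dt\le1/|\lambda|$. Hence $\|\mathsf v\|_\infty\le C\|g_1\|_{L^1_xL^\infty_t}$, and by Schur's test $\|\mathsf v_t\|_2\le C\|\D_tg_1\|_{L^1_xL^2_t}$. Finally $\mathsf v_x=(\lambda-b\D_x)^{-1}(g_1-\mathsf v_t)$, and this inverse is convolution with a decaying exponential.
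\end{proof}

\begin{prop}\label{enter}
Given $K,\delta,\delta_1$ and a compact subset of $\cU^*$, there is $\delta_2>0$ as follows. Suppose $\ou$ is global with values in that set, and that the left side of \eqref{relax} is at most $\delta_2$ for some continuous $z_0,M$ with $|M|\le K-1$. Then there are smooth masses bounded by $K$, a smooth initial value for $\phi$ at a time $t_b$, and a time $t_a\ge\max(t_b,t_\sharp)$, such that for all $t\ge t_a$ we have $\|w\|_1\le\delta_1/2$, and \eqref{B} and \eqref{B'} hold with right sides divided by four.
\end{prop}

\begin{proof}
\textbf{1.} Replace $z_0,M$ by smooth approximations, at the cost of doubling $\delta_2$. Since $\ou_x$ is bounded for $t\ge1$, we have $\|\ou-W(\cdot-z_0)\|_\infty\le C\delta_2^{1/2}$ after some time $t_b$. Set $\phi(t_b)=z_0$. Then
\[
\phi_t=-\ell\cdot(W(\phi-z_0)-W(0))+O(\delta_2^{1/2}),\qquad\ell\cdot W'(0)>0,
\]
so $|\phi-z_0|\le C\delta_2^{1/2}$ for all later times. Thus for any given small $\varrho$ we can arrange that $\|w\|_1\le\varrho^5$ and $\|w\|_\infty\le\varrho^2$ for $t\ge t'-1$, where $t'\ge8\varrho^{-2}$.

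\textbf{2.} We have $w_t+\cM w=f:=Q-(\D_t+\cM)\theta$, with
\[
\|f\|_2\le C_K(\|w\|_\infty+t^{-1/2})\big(\|w_x\|_2+|w|_{x=0}|+t^{-3/4}\big).
\]
Suppose that $1\le s\le\varrho^2t/8$, and that $\|w\|_\infty\le\varrho s^{-1/2}$ on $[t-s,t]$. Multiply $w$ by a time cutoff vanishing at $t-s$ and equal to $1$ at $t$. For small $\varrho$, \eqref{E} absorbs the terms in $w_x$ and $w|_{x=0}$. Since $\|w\|_2\le\varrho^3s^{-1/4}$, the total source is then at most $C_K\varrho^{5/2}s^{-3/4}$ in $L^2_{t,x}$. Lemma \ref{smooth} gives
\begin{equation}\label{gain}
\|w(t)\|_\infty+\|\varpi_sw_x(t)\|_2\le C_K\varrho^{5/2}s^{-1/2}\le\varrho^2s^{-1/2}.
\end{equation}

\textbf{3.} Take $s(t)=\max(1,\varrho^2(t-t')/8)$. This function varies by a factor at most $2$ on $[t-s(t),t]$. So by continuity \eqref{gain} holds with $s=s(t)$ for all $t\ge t'$. For large $t$ it gives
\[
\|w\|_\infty+\|\varpi_tw_x\|_2\le C\varrho^{1/2}t^{-1/2}.
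\]
The same bound for $\|w_{xx}\|_2$ follows from parabolic smoothing for $v_x$ on $[t-1,t]$. Finally $\|w\|_2^2\le\|w\|_1\|w\|_\infty$, and $\phi$ is bounded. Choose $\varrho$ small and then $t_a$ large.
\end{proof}

\begin{lem}\label{exact}
If the hypotheses of Proposition \ref{long} hold with $\eps=0$, then $V$ is admissible.
\end{lem}

\begin{proof}
Now $\eta=|w|$, and \eqref{G} holds for all time. Let $\tilde n_j$ be $n_j$ multiplied by a cutoff that vanishes for $|x|\le X$ and equals $1$ for $|x|\ge X+1$, extended by zero to the other side. By \eqref{nj} and (d), $\tilde n_j$ solves a Burgers or heat equation on $\bR$, with a source of $L^1_x$ norm at most $C(e_j+t^{-1-\kappa})$. This is integrable in time.

The unforced equation is an $L^1$ contraction, and its $L^1$ solutions converge in $L^1$ to diffusion waves \cite{H}. Hence so does $\tilde n_j$. If $j$ is incoming, the limiting wave moves into the half-line where $\tilde n_j=0$. So its mass is zero, and $\cG_j\to0$ for each $y$.

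The variable $y$ effectively ranges over a compact set. For incoming $j$, $\cG_j$ is continuous in $y$, and by \eqref{Gj} the function $\cG_j+Ct^{-\kappa}$ is nonincreasing in $t$. By Dini's theorem $\cG_j\to0$ uniformly. Then \eqref{Gj} and \eqref{reflect} show that
\[
\int_t^\infty\Big(|v|_{x=0}|+\sum e_j\Big)dt'\to0\quad\text{uniformly in }y.
\]
Thus $\phi$ and the masses of the $\tilde n_i$ converge uniformly to continuous limits. At a fixed time the $\tilde n_i$ form a compact subset of $L^1$, so their convergence is uniform too. Since $\|v-\sum\tilde n_j\|_1\to0$, this is \eqref{relax}.
\end{proof}

\section{Convergence for unprepared data}

\begin{proof}[Proof of Theorem \ref{main}]
Take $K=1+\sup|M|$, and $m,\delta,\delta_1$ as in section \ref{s4}. Proposition \ref{enter} provides smooth masses, times $t_b\le t_a$, and a value $\phi(t_b)$. Let $E-1$ be the supremum of $\cN_m(s)$ over $2t_a\le s\le4t_a$ for $\eps=0$. Let $t_0,T$ be given by Proposition \ref{long}.

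For $\eps>0$, define $\phi$ by \eqref{front} with the same value at $t_b$. By Lemma \ref{finite}, $\phi$ converges with all its derivatives on $[t_b,2t_0]$ as $\eps\to0$. Write
\[
v=(u-u^a)(x+\phi)+u^a(x+\phi)-u^a(x).
\]
The part of the last difference that comes from $u^a-W$ is $O(\eps)$, together with its derivatives, and is supported in $|x|\le C/\eps$. It contributes $O(\eps^{1/2})$ to the $L^2$ norms and to $\int\eta$. The other terms converge in the seminorms of Lemma \ref{finite}. So the hypotheses of Proposition \ref{long} hold for small $\eps$.

Hence the solution exists up to $T/\eps$, with $|v|\le Ct^{-1/2}$ and $|\phi|\le Ct^{0.26}$. Extend $\phi$ to $t\le t_b$ independently of $t$. For $t\le2t_0$, Lemma \ref{finite} bounds $v$. Returning to the original variables with $\psi^\eps=\psi+\eps\phi$ gives the Theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{basin}]
\textbf{1. Part (a).} Take $\eps=0$, $M=0$, $E=1$, $t_a=t_\sharp$ and $\phi(t_a)=0$ in Proposition \ref{long}. This fixes $t_0$. For $\ou_0=W$ we have $v=0$ and $\phi=0$. By Lemma \ref{finite}, the hypotheses of the Proposition hold if $m'$ is large and $\delta'$ is small. Lemma \ref{exact} applies.

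\textbf{2. Part (b).} We use \cite[Theorem 1]{BB}. For a system $u_t+A(u)u_z=bu_{zz}$ that is strictly hyperbolic near a compact set, it gives constants $\delta_*,C,L$ independent of $b>0$ with the following property. Data of variation less than $\delta_*$, with limit at $-\infty$ in that set, generate global solutions satisfying
\[
\mathrm{TV}\,u(t)\le C\,\mathrm{TV}\,u(0),\qquad\|u(t)-\tilde u(t)\|_1\le L\|u(0)-\tilde u(0)\|_1 .
\]
For \eqref{frozen} these constants are uniform in $y$. To see this, remove $\psi_t$ by a translation, and adjoin the components of $\nabla_y\psi$ as constant unknowns with large distinct speeds.

Let $\ou^\tau$ have data $W+\tau(\ou_0-W)$, $0\le\tau\le1$, and put $L'=L\sup_y\|\ou_0-W\|_1$. These solutions take values in one compact set, and
\[
\|\ou^\tau(t)-\ou^{\tau'}(t)\|_1\le L'|\tau-\tau'|\qquad\text{for all }t,y .
\]
The value $\tau=0$ is admissible. If $\tau$ is admissible, its masses are bounded by $L'$, because the diffusion waves separate from each other and from the front. So one $K$, and hence one $\delta_2$ in Proposition \ref{enter}, serves for all admissible $\tau$.

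If $\tau$ is admissible and $L'|\tau'-\tau|\le\delta_2$, then Proposition \ref{enter} applies to $\ou^{\tau'}$. Its conclusions give the hypotheses of Proposition \ref{long} with $\eps=0$, so $\tau'$ is admissible by Lemma \ref{exact}. After finitely many steps we reach $\tau=1$.
\end{proof}

\end{document}
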